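\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathcal X}
\newcommand{\nund}{{\underline n}}

\begin{document}

\title[Chaos of positive measure]{Chaos of Positive Measure in Hamiltonian Polymatrix Replicators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Numerical experiments suggest that Hamiltonian polymatrix replicators have chaotic seas, but the chaotic sets known to exist are horseshoes, which have measure zero. We prove that every prism of dimension at least four carries such a system with a positive Lyapunov exponent on a set of positive Lebesgue measure, and that this happens for an open set of $3\times3$ zero-sum games. In a four species Volterra food chain whose basal species grows slowly, we show that chaotic orbits fill nearly all of a high energy level.
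\end{abstract}

\maketitle

\section{Introduction}

Zero-sum replicator equations and Volterra's predator-prey equations are the basic conservative models of Evolutionary Game Theory and population dynamics. The former belong to the class of \emph{Hamiltonian polymatrix replicators} of Alishah and Duarte~\cite{AD}, which are flows on prisms, that is, on finite products of simplices.

In dimension four these systems appear to be chaotic. Duarte, Fernandes and Oliva~\cite{DFO} argued that complex dynamics occurs in a food chain with four species. Sato, Akiyama and Farmer~\cite{SAF} computed positive Lyapunov exponents for two players learning a zero-sum game with three strategies each. Alishah, Duarte and Peixe~\cite{ADP1} proved the existence of horseshoes in some Hamiltonian replicators, using a piecewise linear model of the flow near the edges of the prism. In~\cite{ADP2} they showed that this model is a Poisson map, and explored its chaotic orbits in an example on $\Delta^4\times\Delta^1$.

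A horseshoe has zero volume, so it does not explain what is seen from a random initial condition. Call a point $x$ \emph{chaotic} for a flow $\phi^t$ if
\[
\limsup_{t\to\infty}\tfrac1t\log\|D\phi^t(x)\|>0 .
\]
The question raised by the experiments is whether chaotic points can have positive measure. This is an instance of the positive metric entropy problem. Berger and Turaev~\cite{BT} obtained positive metric entropy by smooth perturbations near elliptic points, and the case of the standard map with large parameter was recently settled in~\cite{OAI}; see also~\cite{Sl}. These results do not apply to games, whose vector fields form a finite dimensional family with no explicit Poincar\'e maps.

Our main result states that on every prism of dimension at least four there are Hamiltonian polymatrix replicators whose chaotic points have positive Lebesgue measure. They include a nonempty open set of $3\times3$ zero-sum games and a nonempty open set of symmetric zero-sum games with five strategies (Theorem~\ref{thm:main}). The dimension four is optimal. We deduce this from a stronger statement about food chains, valid for all interaction strengths. If the basal species grows slowly enough, chaotic points fill all but a fraction $O(\log E/E)$ of the level of energy $E$ (Theorem~\ref{thm:chain}). We do not prove ergodicity, and we do not treat the particular matrices simulated in~\cite{SAF,ADP2}.

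Both results rest on a theorem about strong twists of a disc composed with an analytic map (Theorem~\ref{thm:twist}). Its proof follows the strategy of~\cite{OAI}. From there we take the growth deficit, the use of a cancellation estimate together with a product estimate across fast orbit segments, the four-point inequality, and the covering argument at matched scales. The cancellation estimate in~\cite{OAI} depends on the explicit sine function. Here it comes from an orientation argument which needs no formula for the map (Lemma~\ref{lem:orient}). We also have to handle slow mixing and unbounded derivatives, and we replace the limiting argument of~\cite{OAI} by a direct recursive inequality. No result of~\cite{OAI} is assumed.

The rest of the text is arranged as follows. Section~\ref{sec:outline} outlines the argument. Section~\ref{sec:twist} introduces kicked twist maps. Sections~\ref{sec:folds} and~\ref{sec:bridges} contain the two main estimates, which are combined in Section~\ref{sec:scales}. Section~\ref{sec:chain} treats food chains and Section~\ref{sec:poly} treats polymatrix replicators. Section~\ref{sec:example} exhibits an explicit family of games.

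\section{Outline of the construction}\label{sec:outline}

Consider a chain of four species in which species $i+1$ feeds on species $i$, and let the growth rate of species $1$ be $1/N$, with $N$ large. For a time of order $N$ species $2$ is almost absent. Species $1$ slowly recovers, while species $3$ and $4$ oscillate on their own. Then species $2$ has a short outbreak, which depletes species $1$ and kicks the oscillator. The Poincar\'e map on an energy level is therefore the composition of a scattering map $S$, which has a limit as $N\to\infty$, with a twist of strength $N$.

At most points this map stretches by a factor of order $N$. Near the points where $S$ makes the invariant circles of the twist tangent to each other, the accumulated growth may be lost. We measure the loss along an orbit segment by its \emph{deficit}, and prove two estimates.

A \emph{fold} is a long stretch of almost maximal growth which is then undone at the same rate. Folds are exponentially rare. Otherwise the future of many orbits would be a copy of their past. The correspondence between the two would preserve orientation, because it is given by iterates of the map. It would also reverse orientation, because it exchanges a monotone twist with its inverse.

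A \emph{bridge} is a long orbit segment with small deficit. Events at its two ends are independent up to a constant factor.

Together these estimates show that the mean deficit $e_n$ per step, over $n$ steps, satisfies $e_{n}\le C\varepsilon+Ce_{n/2}^2$ with $\varepsilon$ small. Hence it stays small for all $n$.

\section{Kicked twist maps}\label{sec:twist}

Let $h$ be a proper real analytic function on $\R^2$ whose only critical point $o$ is a nondegenerate minimum, with $h(o)=0$. Let $D=\{h<E\}$. We write $|\cdot|$ for area or length, and rescale the plane so that $|D|=1$. The level curves of $h$ are called \emph{circles}. On $D\setminus\{o\}$ we use action-angle coordinates $(\theta,J)\in\R/\mathbb Z\times(0,1)$, where $J$ is the area enclosed by a circle and $d\theta\wedge dJ$ is the area form. The function $J$ and the vector field $\partial_\theta$ extend analytically to $o$, where they vanish.

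Let $S:D\to D$ be an analytic symplectic diffeomorphism. Let $\omega$ be a function such that $\omega\circ J$ is analytic on $D$ and $\omega'\ne0$ on $(0,1)$.

\begin{defn}\label{def:family}
A \emph{kicked twist family} with limit $(S,\omega)$ is a sequence of maps $f=f_N$, indexed by real numbers $N\to\infty$, with the following properties.
\begin{itemize}
\item[(a)] Each $f$ is a smooth symplectic diffeomorphism between two open subsets of full measure of an open set $\Sigma_N\subset\R^2$. The sets $\Sigma_N$ are uniformly bounded and $|\Sigma_N|\to1$.
\item[(b)] On each compact subset of $D$, for large $N$,
\[
f=T_N\circ S_N,\qquad T_N(\theta,J)=(\theta+N\omega_N(J),J),
\]
where $S_N\to S$ and $\omega_N\circ J\to\omega\circ J$ in the $C^4$ topology on compact sets.
\item[(c)] Let $N^{-W(z)}$ be the supremum of the radii $r\le1/N$ such that $f$ is defined on the ball $B(z,r)$ and its derivatives of orders $1$ to $4$ are bounded there by $1/r$. Then the functions $W=W_N$ are uniformly integrable.
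\end{itemize}
\end{defn}

Notice that $N^{-W}$ is $1$-Lipschitz, and that $W\le5$ on any compact subset of $D$ for large $N$.

\begin{theorem}\label{thm:twist}
There is an absolute constant $C$ with the following property. Suppose that $Y_0\subset(0,1)$ is an open interval with $|Y_0|>1-\varepsilon$, and that no circle with action in $Y_0$ is $S$-invariant. Then, for every kicked twist family with limit $(S,\omega)$ and all large $N$,
\[
\Bigl|\Bigl\{z:\lim_{n\to\infty}\tfrac1n\log\|Df_N^n(z)\|\ge\tfrac12\log N\Bigr\}\Bigr|\ge1-C\varepsilon .
\]
\end{theorem}

The proof ends in Section~\ref{sec:scales}. We may assume that $\varepsilon$ is small and that $Y_0$ is maximal. The annulus $\{J\in Y_0\}$ is then $S$-invariant up to a null set. Put $M=N\log N$.

Until the end of the proof, $C$ and the constants implicit in $O(\cdot)$ are absolute. A subscript indicates dependence on the set named and on $(h,S,\omega)$. Terms $o(1)$ tend to zero as $N\to\infty$, uniformly in the orbit and in its length. We fix absolute constants in this order: $L$ large, $\eta\ll1/L$, $\kappa_0\ll\eta$, $\kappa=\eta\kappa_0/1000$, a large power of two $R$, and a power of two $K\gg R/\kappa$.

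\subsection{Transversal points}
Set
\[
F^+=\omega\circ J\circ S,\qquad F^-=-\omega\circ J\circ S^{-1},\qquad
\tau^\pm=F^\pm_J/F^\pm_\theta ,
\]
where subscripts denote partial derivatives. A point $z$ is \emph{transversal} if $F^+_\theta(z)\neq0$, or equivalently $F^-_\theta(Sz)\ne0$. If $S$ maps a circle into a circle, that circle is invariant, since $S$ preserves area. Hence $F_\theta^\pm\not\equiv0$, and almost every point is transversal.

\begin{lemma}\label{lem:indep}
For each sign, the functions $1,F^\pm_\theta,F^\pm_J$ are linearly independent on every circle whose action lies outside a discrete subset of $(0,1)$.
\end{lemma}

\begin{proof}
Their Gram determinant is analytic in $J$. Suppose it vanishes identically, and omit the sign. Outside a discrete set of actions, $1$ and $F_\theta$ are independent, so $F_J=\alpha(J)F_\theta+\beta(J)$. Then $\frac{d}{dJ}\int F_\theta^2\,d\theta=2\alpha\int F_\theta F_{\theta\theta}\,d\theta=0$. The integral tends to $0$ as $J\to0$. Hence $F_\theta\equiv0$, a contradiction.
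\end{proof}

Choose a compact set $G\subset\{J\in Y_0\}$ of transversal points such that $G$ and $S(G)$ avoid the exceptional circles of Lemma~\ref{lem:indep}. We take it so large that some Lipschitz function $\chi:\R^2\to[0,1]$, equal to $1$ outside $G$, has $\int_D\chi<2\varepsilon$. An integer $m$, depending on $G$, is fixed in Section~\ref{sec:bridges}. Then we choose a compact set $G'\supset G$ of transversal points and a similar function $\chi'$, with $\int_D\chi'<\varepsilon/m$. Define the \emph{weight}
\[
w=\chi W+m\chi' .
\]
Let $\PP$ and $\EE$ refer to normalized area on $\Sigma_N$. For large $N$ we have $\EE w\le C\varepsilon$. On the balls of radius $M^{-C(1+w(z))}$ around $z$ and $f(z)$ respectively, the maps $f$ and $f^{-1}$ are defined and
\begin{equation}\label{eq:crude}
\|Df^{\pm1}\|\le M^{1+w(z)},\qquad \|D^lf^{\pm1}\|\le M^{C(1+w(z))}\quad(l\le4).
\end{equation}
The bounds for the inverse follow from $\det Df=1$.

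\begin{remark}\label{rem:back}
We have $S_Nf^{-1}S_N^{-1}=T_N^{-1}S_N^{-1}$. Hence every statement about forward iterates has a backward version. In it the coordinates $(\theta,J)\circ S_N$ are used near transversal points, and $F^-,\tau^-$ replace $F^+,\tau^+$. These coordinates preserve both area and orientation.
\end{remark}

\subsection{Deficits}
For an orbit $z_i=f^i(z)$ and integer times, put
\[
d(a,b)=\log_M\|Df^{b-a}(z_a)\|,\qquad
(a|c)_b=\tfrac12\bigl(d(a,b)+d(b,c)-d(a,c)\bigr).
\]
For $A\in SL_2(\R)$, the number $2\log\|A\|$ is the hyperbolic distance from $\mathrm i$ to $A\mathrm i$. So $d$ is a pseudometric, and the four-point inequality of the hyperbolic plane gives
\begin{equation}\label{eq:four}
(a|c)_b\ge\min\{(a|a')_b,(a'|c)_b\}-o(1).
\end{equation}
The \emph{deficit} of a time interval $I=[a,b]$, and its mean, are
\[
\Delta(I)=\Delta(a,b)=\sum_{a\le i<b}\bigl(1+2w(z_i)\bigr)-d(a,b),\qquad
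e_n=\frac{\EE\Delta(0,n)}n .
\]
The deficit is at least $\sum_{a\le i<b}w(z_i)$, and at least $|I|-d(a,b)$. Moreover,
\begin{equation}\label{eq:add}
\Delta(a,c)=\Delta(a,b)+\Delta(b,c)+2(a|c)_b\qquad(a\le b\le c).
\end{equation}
Thus $\Delta$ is superadditive and increases with the interval, and $e_n\le e_{2n}$.

An interval $I$ is \emph{bad} if $\Delta(I)>\eta|I|$. A time is \emph{free} in $I$ if it lies in no bad subinterval of $I$. A minimal cover by intervals splits into two disjoint families, so at most $4\Delta(I)/\eta$ times of $I$ are not free.

\begin{lemma}\label{lem:free}
Let $j$ be free in $[a,b]$, with $a<j<b$. Then $z_k\in G$ for $a\le k<b$ with $|k-j|\le2L$. The most contracted direction of $Df^{k-j}(z_j)$ is within $o(1)$ of $\ker dF^+$ if $j<k\le b$, and within $o(1)$ of $\partial_\theta$ if $a\le k<j$. Consequently $(a|k)_j=o(1)$ for $j<k\le b$.
\end{lemma}

\begin{proof}
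The weights of these points $z_k$ are less than $1$, which gives the first claim. Let $A_k=Df^k(z_j)$. The sine of the angle between the most contracted directions of $A_k$ and $A_{k+1}$ is at most
\[
\|Df(z_{j+k})\|/(\|A_k\|\|A_{k+1}\|)\le M^{-2k+O(\eta k)}.
\]
The sum over $k\ge1$ is $o(1)$, and the same holds backwards. For one step the directions are given by Definition~\ref{def:family}(b). On $G$ the angle between the two limiting directions is bounded below, which gives the last claim.
\end{proof}

\subsection{Slopes}
Let $e,e'$ be tangent vectors at $z$ with $\det(e,e')=1$, and put $v_k=Df^k(z)e$. Given a vector $n_k$ transversal to $v_k$, define $\sigma_k$ by
\begin{equation}\label{eq:sigma}
Df^k(z)(e'-\sigma_ke)=n_k/\det(v_k,n_k).
\end{equation}
Comparing two consecutive times gives
\begin{equation}\label{eq:tele}
\sigma_{k+1}-\sigma_k=\frac{\det(Df(z_k)\,n_k,\,n_{k+1})}{\det(v_k,n_k)\det(v_{k+1},n_{k+1})}.
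\end{equation}
Unless otherwise stated, $n_k$ is the Euclidean unit normal to $v_k$. The absolute value of \eqref{eq:tele} is then at most $\|Df(z_k)\|/(|v_k||v_{k+1}|)$.

A curve $\gamma(s)=(\theta(s),J(s))$ is \emph{$\Lambda$-flat}, for $\Lambda\ge1$, if $|J'|\le N^{-1/2}|\theta'|$ and $|\gamma^{(l)}|\le\Lambda^{l-1}|\theta'|^l$ for $l=2,3,4$.

\begin{lemma}\label{lem:flat}
Let $\gamma$ be a $\Lambda$-flat curve in a compact set $\mathcal K$ of transversal points. Then $f\circ\gamma$ is $\max\{1,C_{\mathcal K}\Lambda/N\}$-flat, and its angular speed is $N(F_\theta^++o(1))\theta'$. For $v_k=\gamma'$ and $n_k=n_{k+1}=\partial_J$, the right side of \eqref{eq:tele} equals
\[
(\tau^+(\gamma)+o(1))/\theta'^2,
\]
and its derivative of order $l\le3$ in $s$ is at most $C_{\mathcal K}\Lambda^l|\theta'|^{l-2}$.
\end{lemma}

\begin{proof}
In these coordinates $f=(NF^++o(N),\,J\circ S+o(1))$ in the $C^4$ sense. The first claim follows from the chain rule. The right side of \eqref{eq:tele} is $\theta'^{-2}$ times a function of $(\gamma,J'/\theta')$. This function converges in the $C^3$ sense to $F^+_J/(F^+_\theta+F_J^+J'/\theta')$, which gives the other claims.
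\end{proof}

For fixed $n$, the points $z_0,\dots,z_n$ lie in a compact set of transversal points with probability as close to $1$ as we wish. Therefore
\begin{equation}\label{eq:fixed}
d(0,n)\to n\ \text{ in probability},\qquad \limsup_{N\to\infty}e_n\le C\varepsilon\qquad(n\text{ fixed}).
\end{equation}

\section{Folds}\label{sec:folds}

\begin{defn}
An orbit has a \emph{fold} of size $g$ at time $i$ if each of $\Delta(i-g,i)$, $\Delta(i,i+g)$ and $d(i-g,i+g)$ is at most $\kappa_0g$.
\end{defn}

\begin{proposition}\label{prop:fold}
For large $N$ and all $g$, a fold of size $g$ at time $0$ has probability at most $C'2^{-g}$, where $C'$ does not depend on $N$ or $g$.
\end{proposition}

We shall see that a fold forces $\tau^+$ and $\tau^-$ to agree modulo quadratic polynomials. These functions play the role of Tsujii's templates~\cite{Ts}. We first study when they can agree.

\subsection{Matching states}
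Let $\XX=G\times S(G)\times(\R\setminus\{0\})$. For a \emph{state} $\xi=(z^+,z^-,c)\in\XX$, let $\xi_s=(z_s^+,z_s^-,c)$ be obtained by adding $s$ to the angle of $z^+$ and $cs$ to the angle of $z^-$. Define
\begin{align*}
\pi(\xi)&=\bigl(J(z^+),\,J(z^-),\,c\bigr),\\
\pi'(\xi)&=\bigl(J(Sz^+),\,J(S^{-1}z^-),\,cF^-_\theta(z^-)/F^+_\theta(z^+)\bigr).
\end{align*}
Let $\MM$ be the set of states for which the meromorphic function
\begin{equation}\label{eq:match}
s\longmapsto\tau^-(z^-_s)-c^2\tau^+(z^+_s)
\end{equation}
is a polynomial of degree at most two. Let $\mathcal C$ be the set of values of $c$ on $\MM$.

\begin{lemma}
The set $\MM$ is compact, $\mathcal C\subset\mathbb Q$, and on $\MM$ the function \eqref{eq:match} is constant.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:indep}, $\tau^\pm$ is not constant on the circles involved. Being periodic, it is not a polynomial in $\theta$. The set $\MM$ is given by the equations $\partial_\theta^l\tau^+(z^+)=c^{l-2}\partial^l_\theta\tau^-(z^-)$ for $l\ge3$. So it is closed, and $|c|$ cannot tend to $0$ or $\infty$ on it. On $\MM$ the nonconstant function $\partial_\theta^3\tau^+(z_s^+)$ has periods $1$ and $1/c$. Hence $c$ is rational, and \eqref{eq:match} is a periodic polynomial.
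\end{proof}

Let $\MM_1$ be the compact set of $\xi\in\MM$ for which $cF^-_\theta(z_s^-)/F^+_\theta(z_s^+)$ is independent of $s$ and belongs to $\mathcal C$. The next lemma uses the monotonicity of the twist.

\begin{lemma}\label{lem:orient}
For every $\xi\in\XX$, only countably many $s$ satisfy $\xi_s\in\XX$ and $\pi'(\xi_s)\in\pi(\MM_1)$.
\end{lemma}

\begin{proof}
Write $\pi'(\xi_s)=(J^+(s),J^-(s),c(s))$. Differentiating $\pm\omega(J^\pm(s))=F^\pm(z^\pm_s)$ gives $\dot J^\pm\ne0$ and $c(s)=-\omega'(J^-)\dot J^-/(\omega'(J^+)\dot J^+)$. Since $\omega'$ has constant sign,
\begin{equation}\label{eq:sign}
c(s)\,\dot J^-/\dot J^+<0 .
\end{equation}
Suppose there are uncountably many such $s$. For each of them there are $b\in\R$ and $c'\in\mathcal C$ such that, with $c=c(s)\in\mathcal C$ and for all $\theta$,
\begin{align}
\tau^-(c\theta+b,J^-)&=c^2\tau^+(\theta,J^+)+\mathrm{const},\label{eq:m1}\\
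cF^-_\theta(c\theta+b,J^-)&=c'F^+_\theta(\theta,J^+).\label{eq:m2}
\end{align}
We may assume that $c$ and $c'$ are the same for all these $s$. Some pair $(s_0,b_0)$ is a limit of other pairs $(s_n,b_n)$. Divide the increments of \eqref{eq:m2} by $|s_n-s_0|+|b_n-b_0|$ and pass to a subsequence. This gives $(\alpha,\beta)\neq(0,0)$ such that
\[
c\beta F^-_{\theta\theta}+c\alpha\dot J^-F^-_{\theta J}=c'\alpha\dot J^+F^+_{\theta J}.
\]
Here $\alpha\ne0$, because $F^-_{\theta\theta}\not\equiv0$ on the circle. Integration in $\theta$ gives
\[
\beta F^-_\theta+\alpha\dot J^-F^-_J=c'\alpha\dot J^+F^+_J+\mathrm{const}.
\]
By \eqref{eq:m1} and \eqref{eq:m2}, both $F^-_\theta$ and $F_J^--cc'F_J^+$ are constant multiples of $F^+_\theta$. Hence $(c\dot J^--\dot J^+)F^+_J$ is a linear combination of $1$ and $F^+_\theta$. The coefficient is nonzero by \eqref{eq:sign}. This contradicts the choice of $G$.
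\end{proof}

Fix an absolute $\varepsilon_1>0$ with $12\,(10\varepsilon_1)^{1/100}\le\frac12$. We claim that there are an open neighborhood $U_1$ of $\pi(\MM_1)$ and a relatively compact open neighborhood $U$ of $\MM$ in $\XX$ such that
\begin{align}
\bigl|\{|s|\le1:\xi_s\in\XX,\ \pi'(\xi_s)\in\overline U_1\}\bigr|&<\varepsilon_1
&&(\xi\in\overline U),\label{eq:U1}\\
\bigl|\{|s|\le1:\xi_s\in\XX,\ \pi'(\xi_s)\in\pi(\overline U)\}\bigr|&<\varepsilon_1
&&(\xi\in\overline U,\ \pi(\xi)\notin U_1).\label{eq:U2}
\end{align}
Recall that length is upper semicontinuous under Hausdorff convergence of compact sets. So Lemma~\ref{lem:orient} provides $U_1$ for which \eqref{eq:U1} holds on a fixed compact neighborhood of $\MM$. If \eqref{eq:U2} failed for arbitrarily small $U$, there would be $\xi\in\MM\setminus\MM_1$ such that the last coordinate of $\pi'(\xi_s)$ lies in $\mathcal C$ for a set of $s$ of positive length. Since $\mathcal C$ is countable, this meromorphic function would be constant, and $\xi$ would belong to $\MM_1$.

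\subsection{Folds along a line}
We may assume that $g$ is large. At a point with a fold, let $e$ be a vector of the canonical basis with $|Df^ge|\ge\frac12\|Df^g\|$. Fix $e$, a unit vector $e'$ with $\det(e,e')=1$, and a line $\ell(t)=\ell(0)+te$. By Fubini's theorem it suffices to bound the length of the set $\mathcal E$ of those $t$ for which $\ell(t)$ has a fold with this choice of $e$.

Put $v_k^\pm=Df^{\pm k}(\ell(t))e$, and let $\sigma^\pm(t)$ be the slope \eqref{eq:sigma} for $f^{\pm g}$. Applying $Df^g$ to $e'-\sigma^-e$ shows that, on $\mathcal E$,
\begin{equation}\label{eq:close}
|\sigma^+-\sigma^-|\le M^{d(-g,g)}/(|v_g^+||v_g^-|)\le M^{-1.9g}.
\end{equation}
Here we used $|v_g^-|\ge M^{-d(-g,g)}|v^+_g|$. In either direction of time, let $w_k$ be the weight of step $k$ and put
\[
\delta_k=1+2w_k-\log_M(|v_{k+1}|/|v_k|)\ge w_k .
\]
On $\mathcal E$ we have $\sum_{k<g}\delta_k\le5\kappa_0g$. An index $j\in[g/10,2g/3]$ is \emph{good} at $t$, in that direction, if the mean of $\delta_k$ is at most $\eta$ on every subinterval of $[0,g]$ containing $j$. All but $O(\kappa_0g/\eta)$ indices in this range are good.

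\begin{lemma}\label{lem:template}
Let $j$ be forward good at $t$, and suppose $M^{-1}\le|r||v_j^+|=o(N)$. Put $\gamma_k(s)=f^k(\ell(t+rs))$ for $|s|\le1$, and write $\gamma_j=(\theta_j,J_j)$. Then $\theta_j'(s)=(1+o(1))\theta_j'(0)$ and $J_j(s)=J_j(0)+o(1)$. There is a polynomial $P$ of degree at most two such that
\[
r^{-2}\sigma^+(t+rs)=P(s)+\frac{\tau^+(\gamma_j(s))+o(1)}{\theta_j'(0)^2}+o(1)
\]
whenever $j$ is also forward good at $t+rs$. The backward version holds too.
\end{lemma}

\begin{proof}
Write $q_k=j-k$. For $k<j$, goodness gives $\sum_{k\le i<j}w_i\le\eta q_k$ and $|\gamma_k'(0)|=M^{-q_k+O(1+\eta q_k)}$. We claim that, for $q_k\ge L$,
\begin{equation}\label{eq:jets}
|\gamma_k^{(l)}(s)|\le M^{-lq_k+O(1+\eta q_k)}\qquad(l=2,3,4,\ |s|\le1).
\end{equation}
Since $L$ is large, \eqref{eq:jets} implies $|\gamma_k'(s)-\gamma_k'(0)|\le M^{-2}|\gamma_k'(0)|$. It also implies that $\gamma_k$ lies in the ball where \eqref{eq:crude} holds. So we may argue by induction on $k$. By the chain rule, $\gamma_k^{(l)}=\sum_{i<k}Df^{k-i-1}\,\mathcal R_i$. The term $\mathcal R_i$ is a sum of higher derivatives of $f$ applied to derivatives of $\gamma_i$, of orders less than $l$ and of total order $l$. Hence $|\mathcal R_i|\le M^{-lq_i+O(1+\eta q_i)}$, while $\|Df^{k-i-1}\|\le M^{q_i-q_k+\eta q_i}$. Summing the geometric series proves \eqref{eq:jets}, the constants being fixed successively for $l=2,3,4$.

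The points $\gamma_k(0)$ with $|k-j|\le2L$ lie in $G$, and these steps stretch $v_k$ by at least $M^{0.9}$. So $\gamma_{j-L}$ is $M^{O(1)}$-flat. By Lemma~\ref{lem:flat}, the following curves up to $\gamma_j$ are $M^{O(1)}$-flat, and they are $1$-flat when $q_k\le L/2$. For $k<j$ they have length $o(1)$, so they stay near $G$. This gives the claims about $\theta_j$ and $J_j$.

Now expand $r^{-2}\sigma^+$ by \eqref{eq:tele}, taking $n_k=\partial_J$ for $j-L\le k\le j+1$. The factor $r^{-2}$ replaces each $v_k$ by $\gamma_k'$. For $q_k>L$, term $k$ has size at most $M^{2q_k+O(1+\eta q_k)}$. By \eqref{eq:crude} and \eqref{eq:jets}, its third derivative is at most $M^{-q_k+O(1+\eta q_k)}$. For $0<q_k\le L$ the third derivative is $o(1)$ by Lemma~\ref{lem:flat}. So the terms with $k<j$ add up to $P(s)+o(1)$. If $j$ is good at $t+rs$, term $j$ is given by Lemma~\ref{lem:flat}, and the terms with $k>j$ add up to at most $M^{-1}/\theta_j'(0)^2$.
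\end{proof}

A pair $(j,j')$ is \emph{admissible} at $t\in\mathcal E$ if $j,j+1$ are forward good, $j',j'+1$ are backward good, and $M^{-0.7}\le|v^-_{j'}|/|v^+_j|\le M^{0.7}$. Its state is $\xi=(z_j,Sz_{-j'},c)$. Here $c$ is the angular component of $v^-_{j'}$, in the coordinates of Remark~\ref{rem:back}, divided by that of $v_j^+$. If $\xi^*$ is the state of $(j+1,j'+1)$ and $c$ is bounded, Lemma~\ref{lem:flat} gives $\pi(\xi^*)=\pi'(\xi)+o(1)$. An admissible pair is \emph{rare} if it is of one of the following types:
\begin{enumerate}
\item $\xi\notin U$;
\item $\xi\in U$ and $\pi(\xi^*)\in U_1$;
\item $\xi\in U$, $\pi(\xi)\notin U_1$ and $\xi^*\in U$.
\end{enumerate}
If three pairs $(j+i,j'+i)$, $i=0,1,2$, are admissible, then one of them is rare. Indeed, if none has type 1 and the first does not have type 2, then the second has type 3.

\begin{lemma}\label{lem:rare}
Let $(j,j')$ be rare at $t$, and let $1/r$ be the angular component of $v_j^+$. Let $X$ be the set of $|s|\le1$ such that $(j,j')$ is rare of the same type at $t+rs\in\mathcal E$. For large $N$, the $N^{-1/2}$-neighborhood of $X$ has length less than $2\varepsilon_1$.
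\end{lemma}

\begin{proof}
Otherwise take counterexamples with $N\to\infty$. We may assume that the sets $\overline X$ converge to a compact set $X_\infty$ with $|X_\infty|\ge2\varepsilon_1$. We may also assume that the states at $t$ converge to $\xi=(z^+,z^-,c)$, where $c$ may be zero or infinite.

Suppose $c$ is finite and nonzero. By Lemma~\ref{lem:template}, the state at $t+rs$ tends to $\xi_s$, and $\xi_s\in\XX$ for $s\in X_\infty$. So types 2 and 3 contradict \eqref{eq:U1} and \eqref{eq:U2}. For type 1, we have $r^{-2}|\sigma^+-\sigma^-|=o(1)$ on $X$ by \eqref{eq:close}. By Lemma~\ref{lem:template}, the bounded function $\tau^+(z_s^+)-c^{-2}\tau^-(z_s^-)$ is within $o(1)$ of a quadratic polynomial on $X$. These polynomials are bounded at three separated points, so a subsequence converges. By analyticity $\xi\in\MM$, although $\xi\notin U$.

If $c$ is infinite, the backward template term tends to zero. If $c=0$, the same happens when Lemma~\ref{lem:template} is applied to the index $j'+1$, because $|r||v^-_{j'+1}|$ tends to infinity and is $o(N)$. In both cases $\tau^+(z_s^+)$ is a polynomial, which is impossible.
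\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fold}]
Let $t\in\mathcal E$. For $j\in[g/4,g/2]$ with $j,\dots,j+3$ forward good, let $j'$ be the first index with $|v^-_{j'}|\ge M^{-1/2}|v_j^+|$. Then $j'=j+O(\kappa_0g)$. If $j'-1,\dots,j'+3$ are backward good, the pairs $(j+i,j'+i)$, $i=0,1,2$, are admissible. The numbers $\log_M|v^+_j|$ at good indices are at least $1-\eta$ apart, so each $j'$ comes from at most $C(1+w_{j'-1})$ indices $j$. Thus only $O(\kappa_0g/\eta)$ indices $j$ are lost, and at least $g/5$ remain.

Keep every twentieth of them. The corresponding indices $j'$ increase by at least $10$ each time, because $\log_M|v_k^-|$ gains at most $(1+\eta)q$ in the $q$ steps after a good index. We obtain $n=\lceil g/100\rceil$ rare pairs $(j_l,j_l')$ in which both indices increase strictly. These pairs and their types can be chosen in at most $12^g$ ways.

Fix one choice, and let $\mathcal F\subset\mathcal E$ be the set where it occurs. Let $r_l(t)$ be the number $|r|$ of Lemma~\ref{lem:rare} for the pair $l$. Goodness gives $r_{l+1}\le N^{-0.9}r_l$. Put $V_l=\bigcup_{t\in\mathcal F}B(t,r_l(t)/10)$. By Vitali's lemma there are disjoint intervals $B(t_i,r_l(t_i)/10)$ such that every $t\in\mathcal F$ satisfies $|t-t_i|\le r_l(t_i)$ and $r_l(t)\le2r_l(t_i)$ for some $i$. Lemma~\ref{lem:rare} gives
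\[
|V_{l+1}|\le\sum_i2\varepsilon_1r_l(t_i)\le10\varepsilon_1|V_l|.
\]
Hence $|\mathcal F|\le(10\varepsilon_1)^{n-1}|V_1|$. The choice of $\varepsilon_1$ finishes the proof.
\end{proof}

\section{Bridges}\label{sec:bridges}

We first construct finite time stable curves. Here $e=\partial_\theta$ and $e'=\partial_J$ in \eqref{eq:sigma}, so that $\sigma_n$ is a smooth function of the point.

\begin{lemma}\label{lem:stable}
There is $\rho>0$, depending only on $G$ and $(h,S,\omega)$, with the following property for large $N$. Suppose $n\ge2L$ and time $0$ is free in $[-1,n]$ for the orbit of $z$. Then the integral curve of $X=\partial_J-\sigma_n\partial_\theta$ through $z$ is defined for $|J-J(z)|\le3\rho$. Along it,
\[
|\sigma_n|\le C_G,\qquad \int|\partial_\theta\sigma_n|\,dJ\le\tfrac12,
\]
and each of its points $z'$ satisfies $|f^kz'-f^kz|\le M^{-k/2}$ for $L\le k\le n$.
\end{lemma}

\begin{proof}
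By Lemma~\ref{lem:free}, $|v_k(z)|=M^{k+O(\eta k)}$ for $1\le k\le n$. Fix a compact neighborhood of $G$ consisting of transversal points. Follow the curve as long as the iterates $f^kz'$ with $k\le L$ stay in this neighborhood, and
\[
|f^kz'-f^kz|\le M^{-k/2},\qquad |v_k(z')|\ge\tfrac14|v_k(z)|\qquad(L\le k\le n).
\]
On this arc \eqref{eq:crude} applies, and gives $|\partial_\theta v_k|\le M^{2k+O(1+\eta k)}$. Take $n_k=\partial_J$ for $k\le L$. For $k\ge L$, the term \eqref{eq:tele} is at most $M^{-2k+O(1+\eta k)}$, and its $\theta$-derivative is at most $M^{-k+O(1+\eta k)}$. For $k<L$ the corresponding bounds are $C_GN^{-2k}$ and $C_GN^{-k}$, by Lemma~\ref{lem:flat}. Therefore $|\sigma_n|+|\partial_\theta\sigma_n|\le C_G$.

The identity
\[
Xf^k=n_k/\det(v_k,n_k)+(\sigma_k-\sigma_n)v_k
\]
shows that $|Xf^k|=o(1)$ for $1\le k\le L$. For $k\ge L$ it gives $|Xf^k|\le M^{-2k/3}$ and $|\partial_\theta Xf^k|\le|v_k|$. Since $Xv_k=\partial_\theta Xf^k+(\partial_\theta\sigma_n)v_k$, we get $|Xv_k|\le C_G|v_k|$ for $k\ge L$. For small $\rho$, all the conditions defining the arc thus hold strictly on $|J-J(z)|\le3\rho$. So the arc extends over this interval.
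\end{proof}

Partition the action axis into intervals $Y$ of length $\rho$, and keep those which meet $J(G)\cup J(SG)$. Decreasing $\rho$, we may assume that their concentric triples $3Y$ have closure in $Y_0$. Consider the Markov operator
\[
\mathcal P\psi(J)=\int_0^1\psi\bigl(J(S(\theta,J))\bigr)\,d\theta
\]
on $L^2(Y_0)$. It is a contraction and preserves integrals.

\begin{lemma}\label{lem:mix}
There is $m\ge2$ such that $\langle1_{3Y'},\mathcal P^{m-1}1_{3Y}\rangle\le20\rho^2$ for all these intervals $Y,Y'$.
\end{lemma}

\begin{proof}
Suppose $\mathcal P\psi=\lambda\psi$ with $|\lambda|=1$. Equality in Jensen's inequality gives $\psi\circ J\circ S=\lambda\,\psi\circ J$ almost everywhere. For $J_1\in Y_0$, the curve $S^{-1}\{J=J_1\}$ is not a circle, so it contains a transversal point. Near this point $(J,J\circ S)$ are coordinates. Hence $\psi$ is almost everywhere constant near $J_1$, and so on all of $Y_0$.

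If a Hilbert space contraction $\mathcal P$ has no eigenvalue of modulus one, then $\langle\psi_1,\mathcal P^k\psi_2\rangle\to0$ along a set of $k$ of density one~\cite[Chapter 16]{EFHN}. Apply this to functions of mean zero. Along such a set, our finitely many products all tend to $9\rho^2/|Y_0|$.
\end{proof}

This fixes $m$, and with it the weight $w$. We also fix a power of two $g_0\ge m+L$, so large that $(C'+1)2^{-g_0}\le\varepsilon$.

\begin{proposition}\label{prop:bridge}
Let $g\ge g_0$, let $I=[a,b]$ with $|I|\ge Rg$, and let $A,B$ be Borel sets. Let $A^*$ be the set of points whose orbit is within $M^{-Rg/10}$ of the orbit of some point of $A$ at all times in $[a,a+4g]$. Define $B^*$ in the same way with $[b-4g,b]$. Then, for large $N$,
\[
\PP\bigl(A\cap B\cap\{\Delta(I)\le3\kappa|I|\}\bigr)\le C\,\PP(A^*)\,\PP(B^*).
\]
\end{proposition}

\begin{proof}
On this event there are at least $|I|/10$ times $j$ such that $j$ and $j+m$ are both free in $I$ and lie in its middle third. By averaging, it suffices to prove the bound when one such $j$ is prescribed. Shift time so that $j=0$, and call the resulting event $\mathcal B$. On it, $z_0,z_m\in G$. Also $z_0,\dots,z_m\in G'$, because their weights are less than $m$.

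Let $B_Y$ be the set of points of $f^m(\mathcal B)$ with action in $Y$. Let $\widehat B_Y$ be the union of the curves of Lemma~\ref{lem:stable} through them, with $n=b-m$, taken over $3Y$. These are integral curves of one vector field, and they lie in $f^m(B^*)$ up to a null set. Hence $\sum_Y|\widehat B_Y|\le4\PP(B^*)$. Their holonomy between circles has Jacobian in $[\frac12,2]$. So, for any graph $\Gamma$ of slope $o(1)$ making one turn in $\{J\in3Y\}$,
\begin{equation}\label{eq:hol}
\int_{\Gamma\cap B_Y}d\theta\le C|\widehat B_Y|/\rho .
\end{equation}
In the same way, the backward version of Lemma~\ref{lem:stable} gives sets $\widehat A_{Y'}$ covering $\mathcal B$, with $\sum_{Y'}|\widehat A_{Y'}|\le4\PP(A^*)$. Each is a union of curves parametrized by $t=J\circ S_N\in3Y'$. The conditional measures of area on these curves have densities at most $C/\rho$.

We now use the averaging argument for standard pairs; see~\cite{Do}. Fix one of the latter curves, and write $z_k(t)=(\theta_k,J_k)$ for its iterates, so that $J_1=t$. As long as they stay in a compact set of transversal points,
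\[
d\theta_k/dt=(1+o(1))\,N^k\omega'(t)\prod_{1\le i<k}F_\theta^+(z_i).
\]
So each such $t$ lies in an interval on which $z_k$ makes one turn, with slope $o(1)$ and asymptotically constant speed, while $J_k$ and the earlier iterates change by $o(1)$. By induction on $k\le m$, the law of $(z_1,\dots,z_k)$ under $dt$ converges weakly, uniformly in the curve. In the limit the angles are independent and uniform, and $J_{i+1}=J(Sz_i)$. Non-transversal points are null for these limit laws, so the restriction to compact sets is harmless. By Lemma~\ref{lem:mix},
\[
|\{t\in3Y':J_m(t)\in3Y\}|\le21\rho^2 .
\]
Cover the parameters of the points of $\mathcal B$ with $J_m\in Y$ by intervals on which $z_m$ makes one turn, with multiplicity at most two. These intervals lie in $\{J_m\in3Y\}$. By \eqref{eq:hol}, the parameters in question have total length at most $C\rho|\widehat B_Y|$. Integrating over the curves gives $|\mathcal B|\le C\sum_{Y,Y'}|\widehat A_{Y'}||\widehat B_Y|$.
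\end{proof}

\section{Positive Lyapunov exponents}\label{sec:scales}

Fix a power of two $n\ge Kg_0$. Put $\bar e=e_{n/2}$, and assume that $\bar e$ is below a small absolute constant. A \emph{scale} is a power of two $g\in[g_0,n/K]$. The \emph{windows} of scale $g$ are the intervals $Q_p=[pg,(p+2)g]$, $p\in\mathbb Z$.

\begin{defn}
A window $Q$ is \emph{light} if $\Delta(Q)\le\kappa g$, and \emph{heavy} otherwise. It is \emph{fair} if $\Delta(Q)\le2\kappa g$. A \emph{gap} is a sequence $Q_p,\dots,Q_q$, with $R\le q-p\le2K$, in which $Q_p$ and $Q_q$ are heavy and the other windows are fair.
\end{defn}

\begin{lemma}\label{lem:concat}
The union of consecutive fair windows $Q_p$ has deficit at most $\sum_p(\Delta(Q_p)+o(1))$.
\end{lemma}

\begin{proof}
Let the first window be $Q_0$, and write $t_p=pg$. We show by induction that $(t_0|t_{p+1})_{t_p}\le(t_{p-1}|t_{p+1})_{t_p}+o(1)$, with the error term of \eqref{eq:four}. The product on the right is at most $\kappa g$. The previous step gives
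\[
(t_0|t_{p-1})_{t_p}=d(t_{p-1},t_p)-(t_0|t_p)_{t_{p-1}}\ge g/2 .
\]
So \eqref{eq:four} proves the claim. Now apply \eqref{eq:add}.
\end{proof}

\begin{lemma}\label{lem:gaps}
The sum over all scales of the probability that a gap starts at $Q_0$ is at most $C\bar e^{\,2}+C\varepsilon$.
\end{lemma}

\begin{proof}
Suppose two orbits are within $M^{-Rg/10}$ at some time of a window $Q$. Then their values of $\min\{\Delta(Q),g\}$ differ by at most $M^{-g}$. Indeed, if one of them has $\Delta(Q)\le g$, its weights in $Q$ add up to at most $g$. By \eqref{eq:crude} and the Lipschitz property of $N^{-W}$, the differences of positions, weights and derivatives in $Q$ are then at most $M^{Cg-Rg/10}$.

For $0\le s\le\kappa/10$, put
\[
\alpha_g(s)=\PP\bigl(\Delta(Q_0)\ge(\kappa-s)g,\ \Delta(Q_2)\le(2\kappa+s)g\bigr).
\]
Markov's inequality gives $\PP(\Delta(Q)\ge\kappa g/2)\le C\bar e$. By Lemma~\ref{lem:concat}, Proposition~\ref{prop:bridge} applies to the union of the inner windows of a gap. So a gap starts at $Q_0$ with probability at most $C\bar e\,\alpha_g(M^{-g})$.

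Write $V(I)=\Delta(I)/|I|$. Let $\nu_g$ be the probability that $V(Q_2)\le\frac12$ and that one of $V(Q_0)$, $V(Q_{R-2})$, $V([0,Rg])$ differs from $V(Q_2)$ by more than $\kappa/20$. Outside this event, the event defining $\alpha_g(s)$ implies $V([0,Rg])\le3\kappa$ and $\Delta(Q_{R-2})\ge0.7\kappa g$. Proposition~\ref{prop:bridge} gives
\[
\alpha_g(s)\le\nu_g+C\bar e\,\alpha_g(s+M^{-g}).
\]
Since $C\bar e\le\frac12$, iterating $g$ times yields $\alpha_g(M^{-g})\le2\nu_g+2^{-g}$.

It remains to show that $\sum_g\nu_g\le C\bar e$. Let $\psi(v)=1-\exp(-v)$. For an interval $I$ with halves $I',I''$, put
\[
\Theta(I)=\psi(V(I))-\tfrac12\psi(V(I'))-\tfrac12\psi(V(I'')).
\]
This is nonnegative, by concavity and superadditivity. It is at least $1/C$ if one of the three values of $V$ is at most $1$ and two of them differ by at least $\kappa/(20R)$. On the event defining $\nu_g$, this occurs for some dyadic subinterval of $[0,Rg]$ of length at least $4g$. Finally, the sum of $\EE\Theta([0,2^k])$ over $2\le2^k\le n/2$ telescopes, and is at most $\EE\psi(V([0,n/2]))\le\bar e$.
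\end{proof}

We \emph{mark} a time $i$ if, for some scale $g$, the interval $[i-4Kg,i+4Kg]$ contains one of the following:
\begin{itemize}
\item a gap of scale $g$;
\item a fold at a multiple of $g$, whose size is a power of two in $[g,Kg]$;
\item for $g=g_0$ only, a heavy window, or an interval $[a,b]$ such that $d(a,b)<(1-\eta/2)(b-a)$.
\end{itemize}
By Lemma~\ref{lem:gaps}, Proposition~\ref{prop:fold} and \eqref{eq:fixed},
\begin{equation}\label{eq:marked}
\PP(i\text{ is marked})\le C\varepsilon+C\bar e^{\,2}.
\end{equation}
The \emph{mass} of $[a,b]$ is $\sum_{a\le i<b}w(z_i)$ plus the number of marked times in $[a,b)$.

\begin{lemma}\label{lem:run}
If $i$ is not marked, then for every scale $g$ the interval $[i-3Rg,i+3Rg]$ contains $R$ consecutive fair windows of scale $g$.
\end{lemma}

\begin{proof}
This is clear for $g_0$. Given such a run at scale $g$, consider the $2R+2$ windows on each side of it. If both sides contained a heavy window, the nearest ones would bound a gap, and $i$ would be marked. So on one side all these windows are light. Their union contains $R$ consecutive windows of scale $2g$. These are fair by Lemma~\ref{lem:concat}, and lie within $6Rg$ of $i$.
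\end{proof}

\begin{lemma}\label{lem:mass}
Every bad interval $I=[a,b]\subset[0,n]$ has mass at least $|I|/(2K)$.
\end{lemma}

\begin{proof}
If $|I|<Kg_0$, then either all its times are marked, or its weights add up to at least $\eta|I|/4$.

Otherwise choose a scale $g$ with $Kg\le|I|<2Kg$, and suppose that the mass is less than $g$. Then any $g$ consecutive times in $[a,b)$ include an unmarked one. Two heavy windows in $I$ are less than $10Rg$ apart. If not, Lemma~\ref{lem:run}, applied to an unmarked time near their midpoint, would give a run of $R$ fair windows between them. This run would lie in a gap, and that time would be marked.

Choose a multiple $c\in I$ of $g$ such that all heavy windows in $I$ lie within $11Rg$ of $c$. Adding a step of weight $w$ to an interval increases its deficit by at most $2+3w$. Together with Lemma~\ref{lem:concat}, this gives
\[
\Delta(a,c),\ \Delta(c,b)\le2\kappa|I|+CRg\le3\kappa|I| .
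\]
By \eqref{eq:add}, $(a|b)_c\ge\eta|I|/4$. Take a power of two $g'\in[\eta|I|/16,\eta|I|/8]$. Since $(a|b)_c\le\min\{c-a,b-c\}+g$, we have $[c-g',c+g']\subset I$. Also $3\kappa|I|\le\kappa_0g'/10$. Hence $|d(c,c\pm g')-g'|\le\kappa_0g'/10$, and
\[
(b|c+g')_c=d(c,c+g')-(c|b)_{c+g'}\ge(1-\kappa_0/5)g' .
\]
The same bound holds for $(a|c-g')_c$. Using \eqref{eq:four} twice, we get
\[
(c-g'|c+g')_c\ge(1-\kappa_0/5)g'-o(1).
\]
Thus $d(c-g',c+g')\le\kappa_0g'$, and there is a fold of size $g'$ at $c$. It marks all of $I$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Let $j_1<\dots<j_s$ be the times in $[1,n-1]$ which are free in $[0,n]$, and put $j_{s+1}=n$. We have $d(j_l,j_{l+1})\ge1-o(1)$. For one step this holds because $z_{j_l}\in G$, and for more steps because $j_l$ is free. By Lemma~\ref{lem:free}, $d(0,j_{l+1})\ge d(0,j_l)+1-o(1)$. Hence $d(0,n)\ge s-o(1)n$.

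Cover the times that are not free by bad intervals, with multiplicity at most two. By Lemma~\ref{lem:mass}, their number is at most $C$ times the mass of $[0,n]$. Taking expectations and using \eqref{eq:marked}, we obtain
\[
e_n\le C\varepsilon+Ce_{n/2}^2 .
\]
This holds for all $N$ beyond a threshold that does not depend on $n$. The induction starts by \eqref{eq:fixed}. As $\varepsilon$ is small, it gives $e_n\le2C\varepsilon$ for every power of two $n$.

The Lyapunov exponent $\lambda$ of $f$ exists almost everywhere by Kingman's theorem. Fatou's lemma gives $\EE(1-\lambda/\log M)^+\le2C\varepsilon$, and Markov's inequality finishes the proof.
\end{proof}

\section{Asymptotic dynamics of food chains}\label{sec:chain}

Consider Volterra's food chain
\begin{equation}\label{eq:chain}
\begin{aligned}
\dot x_1&=x_1(\mu-x_2),&\qquad \dot x_2&=x_2(-r_2+x_1-ax_3),\\
\dot x_3&=x_3(r_3+ax_2-bx_4),&\qquad \dot x_4&=x_4(-r_4+bx_3),
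\end{aligned}
\end{equation}
where all parameters are positive. Arbitrary predator-prey interaction coefficients along a chain take this form after rescaling the populations.

Put $q_3=r_4/b$, $q_1=r_2+aq_3$ and $\bar q_4=r_3/b$. With $u_i=\log x_i$, we use the coordinates
\[
p=u_1,\qquad y=u_2+\tfrac abu_4,\qquad z=(u_3,u_4).
\]
Let $\varphi_q(u)=e^u-q-q(u-\log q)$, and define $\varphi=\varphi_{q_1}$, $p_*=\log q_1$ and $h(z)=\varphi_{q_3}(u_3)+\varphi_{\bar q_4}(u_4)$. Then \eqref{eq:chain} becomes
\begin{equation}\label{eq:ham}
\dot y=\partial_pH,\quad\dot p=-\partial_yH,\quad\dot u_3=-b\,\partial_{u_4}H,\quad\dot u_4=b\,\partial_{u_3}H,
\end{equation}
with Hamiltonian
\[
H_\mu=\varphi(p)-\mu y+h(z)+x_2,\qquad x_2=e^{y-au_4/b}.
\]
Up to a constant, $H_\mu$ is Volterra's integral $\sum(x_i-q_i\log x_i)$, where $q_2=\mu$ and $q_4=\bar q_4+a\mu/b$. Its levels are compact.

\begin{theorem}\label{thm:chain}
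For all $a,b,r_2,r_3,r_4>0$ there are $C$ and $E_0$ with the following property. Given $E_1>E_0$, there is $\mu_0>0$ such that, for $0<\mu<\mu_0$ and $E\in[E_0,E_1]$, the chaotic points of \eqref{eq:chain} have normalized Liouville measure at least
\[
1-C\,\frac{\log E}{E}
\]
in the level $\{H_\mu=E\}$. The same holds for the flow \eqref{eq:ham} of every smooth function $H$ on $\{H_\mu\le E_1+1\}$ with $\|H-H_\mu\|_{C^{10}}\le e^{-1/\mu^2}$.
\end{theorem}

We take $E_0$ so large that this bound is positive. By Pesin's formula, the flow then has positive metric entropy on these levels. The proof needs three lemmas.

Let $\Phi^t$ be the flow of $h$ in the $z$-plane, which is a two species predator-prey system. Its period $\Pi(h)$ is analytic, also at $h=0$, and is increasing~\cite{Wa}. Let $D=\{h<E\}$. Define $p^-(h)<p_*<p^+(h)$ by $\varphi(p^\pm)=E-h$, and set
\[
\omega=(p^+(h)-p^-(h))/\Pi(h).
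\]
This function is analytic on $D$, and its derivative with respect to the action is negative.

The \emph{free flow} is the flow of $H_\mu-x_2$. It is given by $\dot p=\mu$, $\dot y=\varphi'(p)$ and $z(t)=\Phi^t(z)$. Let $Z^\pm(p,y,z)$ be the value of $z$ where the free orbit through $(p,y,z)$ crosses $y=0$ with $\pm(p-p_*)>0$. For $\mu=0$ this is $\Phi^{-y/\varphi'(p)}(z)$.

\begin{lemma}\label{lem:scatter}
Along every orbit in $\{H_0=E\}$, the limits
\[
z_{\rm in}=\lim_{t\to-\infty}Z^+,\qquad z_{\rm out}=\lim_{t\to+\infty}Z^-
\]
exist. The map $S:z_{\rm in}\mapsto z_{\rm out}$ is an analytic symplectic diffeomorphism of $D$.
\end{lemma}

\begin{proof}
On this level $p$ and $z$ are bounded. Since $\dot p=-x_2$, the function $y(t)$ is concave and $e^{y(t)}$ is integrable. So $y\to-\infty$ linearly at both ends, and $p$ crosses $p_*$ exactly once.

Near either end take $y$ as the independent variable. The maps $Z^\pm$ are constant along the free flow, and their derivatives grow polynomially in $|y|$. On the energy level they therefore satisfy an equation
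\begin{equation}\label{eq:wave}
dZ^\pm/dy=X^\pm(y,Z^\pm),\qquad\|X^\pm(y,\cdot)\|_{C^5}\le e^{y/2},
\end{equation}
for $Z^\pm$ in a given compact subset of $D$ and $y$ sufficiently negative. Hence the limits exist, and each identifies the space of orbits diffeomorphically with $D$. These identifications are symplectic, being limits of holonomies between sections $y=\mathrm{const}$.

To prove analyticity, use $e^y$ as a coordinate, so that the vector field extends analytically across $e^y=0$. Following the flow for the time $\Pi(h(z))$ defines an analytic map. It fixes the face $e^y=0$ pointwise, and contracts the normal direction where $p<p_*$. In a complex neighborhood of such a point, its iterates $(p_k,e^{y_k},z_k)$ converge uniformly at a geometric rate. The difference between $y_{k+1}-y_k$ and $\varphi'(p_k)\Pi(h(z_k))$ also decays geometrically. Hence $t_k=k\,\Pi(h(z_k))-y_k/\varphi'(p_k)$ converges to an analytic function $t_\infty$ of $(p,y,z)$. So $z_{\rm out}=\Phi^{t_\infty}(z_\infty)$ is analytic. The same argument applies to $z_{\rm in}$.
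\end{proof}

\begin{lemma}\label{lem:circles}
There is $C_1$ such that, for large $E$, no circle $\{h=h_0\}$ with $C_1\log E<h_0<E-C_1\log E$ is $S$-invariant.
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $a,b,r_2,r_3,r_4$. Suppose the circle is invariant, and consider the orbits of $H_0$ with $z_{\rm in}$ on it. Along them $p$ decreases from $p^+(h_0)\le C\log E$ to $p^-(h_0)$. For large $E$ it passes through $p_1=\log(r_2/2)$. We have
\[
\dot h=ax_2(x_3-q_3)\ge aq_3\dot p .
\]
If $C_1$ is large, it follows that $h\ge h_0/2$ as long as $p\ge p_1$. The values of $z$ on these orbits at a given $p$ form a closed curve. It winds once around the minimum of $h$ when $p$ is near $p^+(h_0)$, and hence also when $p=p_1$. So one of the orbits satisfies
\[
p=p_1,\qquad x_3=q_3,\qquad u_4\le\log\bar q_4-h_0/(2\bar q_4)
\]
at some time, say $t=0$.

For $t\ge0$ we have $x_1\le r_2/2$, so $\dot y<0$ and $\dot u_2\le-r_2/2$. Let $t_1\le\infty$ be the first time at which $x_4=\bar q_4$. Before $t_1$ we have $\dot u_3\ge ax_2$. Since $x_3\le CE$, this gives $\int_0^{t_1}x_2\,dt\le C\log E$. If $t_1$ is finite, then $u_2=y-au_4/b$ has decreased by at least $h_0/C$. So $x_2(t_1)\le Ee^{-h_0/C}\le1$, and $\int_{t_1}^\infty x_2\,dt\le2/r_2$. Thus $p_1-p^-(h_0)\le C\log E$. This implies $E-h_0=\varphi(p^-(h_0))\le C\log E$, which is false for large $C_1$.
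\end{proof}

Now take sequences $N=1/\mu\to\infty$ and $E_N\to E$, and Hamiltonians $H$ as in Theorem~\ref{thm:chain}. In the next proof constants may depend on $E$. On $\{H=E_N\}$ the variables $p$ and $z$ are bounded, and $-CN\le y\le C$. Consider the section
\[
\Sigma_N=\{H=E_N,\ p=p_*,\ \dot p>0\}.
\]
For fixed $p$ and $z$, the condition $\partial_yH<0$ defines an interval of values of $y$. Hence $z$ is a global coordinate on $\Sigma_N$. The induced area form is a constant multiple of $du_3\wedge du_4$. The sets $\Sigma_N$ eventually contain each compact subset of $D$, and lie in $\{h<E+o(1)\}$. Let $f$ be the first return map, restricted to orbits which do not meet $\{p=p_*,\dot p=0\}$ before returning.

\begin{lemma}\label{lem:return}
After symplectic changes of coordinates, and a fixed rescaling of the plane, the maps $f$ form a kicked twist family with limit $(S,\omega)$.
\end{lemma}

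\begin{proof}
Property (a) follows from Poincar\'e recurrence, as the set $\{p=p_*,\dot p=0\}$ is a curve.

For times up to $CN$, the derivatives of the free flow of order at most $6$ are bounded by a fixed power of $N$. Let $K_1$ be a large constant, and call $\{y\le-K_1\log N\}$ the \emph{low zone}. There the true and free vector fields differ by at most $CN^{-K_1}$ in the $C^5$ norm. A passage through it lasts at most $CN$, because $\dot p\ge\mu/2$. By variation of constants, along such a passage the two flows differ by at most $N^{C-K_1}$ in the $C^4$ norm, on a neighborhood of radius $N^{-C}$. In $\{y\le-\sqrt N\}$ the difference is at most $N^Ce^{-\sqrt N}$.

\emph{Property (b).} With $E_N$ in place of $E$, put
\[
T^{\rm in}(z)=\Phi^{N(p^+(h(z))-p_*)}(z),\qquad T^{\rm out}(z)=\Phi^{N(p_*-p^-(h(z)))}(z).
\]
Define $S_N$ on compact subsets of $D$ by $f=T^{\rm out}S_NT^{\rm in}$. Along the orbit leaving $z\in\Sigma_N$, the function $Z^+$ equals $T^{\rm in}(z)$ until $y=-\sqrt N$, up to an error $N^Ce^{-\sqrt N}$ in the $C^4$ norm. From there up to a fixed negative value of $y$, it satisfies an equation of the form \eqref{eq:wave}. The bound in this equation is uniform in $N$, and its right side converges to that for $\mu=0$. The next part of the orbit takes a bounded time, and the descent is treated like the ascent. Hence $S_N\to S$ in the $C^4$ topology on compact sets.

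Multiply the time in $T^{\rm in}$ by a cutoff function of $h$, equal to $1$ for $h\le E_N-2/\log N$ and to $0$ for $h\ge E_N-1/\log N$. This gives a symplectic diffeomorphism of the plane, whose derivatives and those of its inverse are bounded by powers of $N$. On compact subsets of $D$ it conjugates $f$ to $T^{\rm in}T^{\rm out}S_N$, which has the required form. Such a conjugacy changes $W$ by a bounded factor. So it suffices to check (c) for $f$ itself.

\emph{Property (c).} Consider the orbit segment from $z$ to $f(z)$. Let $t(z)$ be the time it spends outside the low zone. Let $\varrho(z)$ be the minimum of $\max\{|p-p_*|,|\dot p|\}$ on it.

In $\{y\le1-K_1\log N\}$ the function $y(t)$ is convex. A visit to this set which reaches the low zone starts with $\dot y\le-1/(CN)$ and ends with $\dot y\ge1/(CN)$, so it crosses $\Sigma_N$. Our segment therefore contains at most two passages through the low zone. Elsewhere we use Gronwall's inequality. With the implicit function theorem, this gives
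\[
W(z)\le C\Bigl(1+\frac{t(z)}{\log N}+\frac{\log^+(1/\varrho(z))}{\log N}\Bigr).
\]

We estimate these terms by Kac's formula: the integral over $\Sigma_N$ of the time spent in a set is at most the Liouville volume of that set. For fixed $(u_1,u_2)$, the function $H$ is uniformly convex in $z$, with bounded Hessian. So the Liouville measure projects to a measure with bounded density in $(u_1,u_2)$.

Given $\delta>0$, let $t_\delta(z)$ be the part of $t(z)$ spent in $\{|p-p_*|\le\delta\}$. Then $\int t_\delta\le C\delta\log N$. Along the segment, $p-p_*$ changes sign only once, and $|\dot y-\varphi'(p)|\le e^{-N^2}$. Outside the low zone, $y$ ranges over an interval of length $C\log N$. Hence $t\le C_\delta\log N+2t_\delta$ for large $N$, and $t/\log N$ is uniformly integrable.

Finally, let $\varrho_0\le N^{-2}$ and consider the set where $|p-p_*|,|\dot p|\le2\varrho_0$. There $h$ is close to $E$, so $u_1$, $u_2$ and an angle in the $z$-plane are coordinates on the energy level. In these coordinates $\partial\dot p/\partial u_2\le-\mu/3$. Both the volume of this set and the area of its intersection with $\Sigma_N$ are therefore at most $CN\varrho_0^2$. A segment with $\varrho(z)\le\varrho_0$ either starts in the set, or spends a time at least $\varrho_0/C$ in it. Hence $|\{\varrho\le\varrho_0\}|\le CN\varrho_0$, and the last term is uniformly integrable as well.
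\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
By compactness of $[E_0,E_1]$, it suffices to prove the estimate for large $N$ along any sequence as above. The area of $\{h\le sE\}$, for $0\le s\le1$, lies between $s^2|D|$ and $s|D|$, because $h$ is convex and $\Pi$ is increasing. By Lemmas~\ref{lem:circles} and~\ref{lem:return}, Theorem~\ref{thm:twist} applies with $\varepsilon=4C_1\log E/E$. So $f$ has a positive Lyapunov exponent outside a set of area $C\varepsilon|D|$, with $C$ absolute. The return time is integrable. By Birkhoff's theorem and recurrence, almost every point with positive exponent for $f$ is chaotic for the flow.

The part $\{y>-\sqrt N\}$ of the energy level has volume $o(N)$. On the remaining part, $(p,z)$ are coordinates and the Liouville density is $N(1+o(1))$. This part fills the convex body $\{\varphi(p)+h(z)<E\}$ up to a set of volume $o(1)$. The flow maps each of its slices $p=\mathrm{const}$ injectively into $\Sigma_N$, preserving area. So the non-chaotic points of each slice have area at most $C\varepsilon|D|$. The convex body has volume at least $|D|/3$ times its width in the $p$ direction. The non-chaotic fraction is therefore at most $3C\varepsilon+o(1)$.
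\end{proof}

\section{Hamiltonian polymatrix replicators}\label{sec:poly}

Let $\nund=(n_1,\dots,n_p)$, and split $n=n_1+\dots+n_p$ strategies into groups $[\alpha]$ of sizes $n_\alpha$. An $n\times n$ matrix $A$ defines the \emph{polymatrix replicator}
\[
\dot x_i=x_i\Bigl((Ax)_i-\sum_{k\in[\alpha]}x_k(Ax)_k\Bigr),\qquad i\in[\alpha],
\]
on the prism $\Gamma_\nund=\Delta^{n_1-1}\times\dots\times\Delta^{n_p-1}$, which has dimension $n-p$. Suppose that there is an interior equilibrium $q$, and that
\[
A=A_0\operatorname{diag}(\lambda_1I_{n_1},\dots,\lambda_pI_{n_p}),
\]
with $A_0$ skew symmetric and all $\lambda_\alpha>0$. The system is then Hamiltonian~\cite{AD}, and we call $(A_0,\lambda,q)$ its \emph{data}.

Explicitly, choose a reference strategy in each group, and let $i^*$ be the reference strategy in the group of $i$. Use the coordinates $u_i=\log(x_i/x_{i^*})$, for $i\ne i^*$. Then $\dot u=B\nabla H$, where
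\begin{align*}
B_{ik}&=(e_i-e_{i^*})^tA_0(e_k-e_{k^*}),\\
H(u)&=\sum_\alpha\lambda_\alpha\Bigl(\log\bigl(1+\textstyle\sum_ie^{u_i}\bigr)-\sum_iq_iu_i\Bigr),
\end{align*}
and the inner sums run over the non-reference strategies of $[\alpha]$. The constant Poisson structure $B$ is the one attached in~\cite{ADP2} to the chosen vertex. Its rank is called the \emph{rank} of the system.

\begin{theorem}\label{thm:main}
Let $\dim\Gamma_\nund\ge4$. There is a skew symmetric matrix $A$, with an interior equilibrium, whose polymatrix replicator has a set of chaotic interior points of positive Lebesgue measure. This system has rank four, and the same conclusion holds for every system of rank four with nearby data. The rank condition is automatic if $\dim\Gamma_\nund\le5$.

In particular, the conclusion holds for a nonempty open set of $3\times3$ two-player zero-sum games, and for a nonempty open set of $5\times5$ skew symmetric payoff matrices.
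\end{theorem}

\begin{proof}
Fix a chain \eqref{eq:chain} to which Theorem~\ref{thm:chain} applies, and let $(\hat q_1,\dots,\hat q_4)$ be its equilibrium. Label the non-reference strategies $1,\dots,n-p$, and put $\hat q_i=1$ for $i>4$. Let $B$ be the skew symmetric matrix whose only nonzero entries above the diagonal are
\[
B_{12}=-1,\qquad B_{23}=-a,\qquad B_{34}=-b .
\]
For small $\nu>0$, let $q\in\Gamma_\nund$ have non-reference coordinates $\nu\hat q_i$. Define $P:\R^n\to\R^{n-p}$ by $(Px)_i=x_i-q_i\sum_{k\in[\alpha]}x_k$ for $i\in[\alpha]$, and put $A=P^tBP$. Then $A$ is skew symmetric, $Aq=0$, and its Poisson structure is $B$.

Substitute $u_i=\hat u_i+\log\nu$ and rescale time by $\nu$. Up to a constant, the Hamiltonian becomes
\[
\frac1\nu\sum_\alpha\log\Bigl(1+\nu\sum_ie^{\hat u_i}\Bigr)-\sum_i\hat q_i\hat u_i .
\]
As $\nu\to0$ it converges to $\sum_i(e^{\hat u_i}-\hat q_i\hat u_i)$, in the $C^\infty$ topology on compact sets. The coordinates $\hat u_i$ with $i>4$ are Casimirs, and on each symplectic leaf the limit system is \eqref{eq:chain}. So, for small $\nu$, Theorem~\ref{thm:chain} applies to an interval of energies on every leaf with $|\hat u_i|\le1$ for $i>4$. By Fubini's theorem the chaotic points have positive measure. Their orbits lie in compact subsets of the interior, so the choice of coordinates does not affect the exponents.

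Now fix $\nu$. A skew symmetric matrix of rank four near $B$ is taken to $B$ by a linear change of coordinates near the identity. The same argument therefore applies to nearby data.

When $n-p=4$ the matrix $B$ is invertible, so every matrix near $A$ has an equilibrium near $q$. This proves the claim for $\nund=(5)$. For $\nund=(3,3)$, assign strategies $1,3$ to the first player and $2,4$ to the second. The diagonal blocks of $B$, and hence those of $A$, then vanish. So $A$ is the matrix of a two-player zero-sum game.
\end{proof}

\begin{remark}
If $\dim\Gamma_\nund\le3$, the rank is at most two. Since $H$ is proper and strictly convex, every interior orbit is then periodic or stationary, and no interior point is chaotic. Thus Theorem~\ref{thm:main} determines exactly the prisms on which these systems can be chaotic on a set of positive measure.
\end{remark}

\section{Example}\label{sec:example}

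Take $a=b=r_2=r_3=r_4=1$ and $\nund=(3,3)$. Up to an additive constant, the construction above gives the zero-sum game in which the row player receives
\[
\begin{pmatrix}
-1+\nu(1+\mu)&\nu(1+\mu)&\nu\mu\\
1+2\nu&-1+2\nu&\nu\\
\nu&\nu&0
\end{pmatrix}.
\]
Its equilibrium strategies are
\[
(2\nu,\ \nu,\ 1-3\nu)\qquad\text{and}\qquad\bigl(\nu\mu,\ \nu(1+\mu),\ 1-\nu(1+2\mu)\bigr).
\]
Choose $\mu>0$ small enough, and then $\nu>0$ small enough. By the proof of Theorem~\ref{thm:main}, the replicator flow of this game on $\Delta^2\times\Delta^2$ has a positive Lyapunov exponent on a set of initial strategies of positive Lebesgue measure. This remains true after any sufficiently small change of the nine payoffs.

\begin{thebibliography}{99}

\bibitem{AD} H. N. Alishah and P. Duarte, \emph{Hamiltonian evolutionary games}, J. Dyn. Games \textbf{2} (2015), 33--49.

\bibitem{ADP1} H. N. Alishah, P. Duarte and T. Peixe, \emph{Asymptotic Poincar\'e maps along the edges of polytopes}, Nonlinearity \textbf{33} (2020), 469--510.

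\bibitem{ADP2} H. N. Alishah, P. Duarte and T. Peixe, \emph{Asymptotic dynamics of Hamiltonian polymatrix replicators}, arXiv:2102.12008.

\bibitem{BT} P. Berger and D. Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. \textbf{349} (2019), 1234--1288.

\bibitem{Do} D. Dolgopyat, \emph{Averaging and invariant measures}, Mosc. Math. J. \textbf{5} (2005), 537--576.

\bibitem{DFO} P. Duarte, R. L. Fernandes and W. M. Oliva, \emph{Dynamics of the attractor in the Lotka--Volterra equations}, J. Differential Equations \textbf{149} (1998), 143--189.

\bibitem{EFHN} T. Eisner, B. Farkas, M. Haase and R. Nagel, \emph{Operator Theoretic Aspects of Ergodic Theory}, Graduate Texts in Mathematics 272, Springer, 2015.

\bibitem{OAI} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint, September 2026, github.com/openai/math.

\bibitem{SAF} Y. Sato, E. Akiyama and J. D. Farmer, \emph{Chaos in learning a simple two-person game}, Proc. Natl. Acad. Sci. USA \textbf{99} (2002), 4748--4751.

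\bibitem{Sl} S. Slijep\v{c}evi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.

\bibitem{Ts} M. Tsujii, \emph{Exponential mixing for generic volume-preserving Anosov flows in dimension three}, J. Math. Soc. Japan \textbf{70} (2018), 757--821.

\bibitem{Wa} J. Waldvogel, \emph{The period in the Lotka--Volterra system is monotonic}, J. Math. Anal. Appl. \textbf{114} (1986), 178--184.

\end{thebibliography}

\end{document}
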